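\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{enumerate}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\one}{\mathbf 1}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Cw}{\mathcal C_1}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\eps}{\varepsilon}

\title[The $q<1$ random-cluster model on arbitrary graphs]{The $q<1$ Random-Cluster Model on Arbitrary Graphs: Uniqueness of the Wired Gibbs Measure}
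\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Park recently proved that the random-cluster model with cluster weight $0<q<1$ on a regular tree has a unique wired DLR measure. We show that uniqueness has nothing to do with the tree. On every infinite, connected, locally finite graph, with arbitrary edge parameters, any wired DLR measure equals the limit of the all-wired finite-volume measures. No invariance of the measure is assumed, and critical parameters are included.

We also prove that this limit satisfies the wired DLR equations on every unimodular random graph. In particular, every Cayley graph has exactly one wired DLR measure for all $p,q\in(0,1)$. The main new tool is an inequality on finite graphs: among all boundary conditions, the all-wired one minimizes the probability that a given vertex is connected to the boundary.
\end{abstract}

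\maketitle

\section{Introduction}

Let $H=(V,E)$ be a finite graph with edge parameters $p_e\in(0,1)$, and let $q>0$. The random-cluster measure of Fortuin and Kasteleyn~\cite{FK,Grimmett} gives $\omega\in\{0,1\}^E$ a probability proportional to
\[
 q^{k(\omega)}\prod_{e\in E}p_e^{\omega(e)}(1-p_e)^{1-\omega(e)},
\]
where $k(\omega)$ counts the open clusters. On an infinite graph one has to decide how infinite clusters are counted. The \emph{wired DLR specification} treats them all as a single cluster. This paper asks how many probability measures satisfy that specification.

When $q\ge1$, the question is studied through the FKG inequality and the resulting ordering of boundary conditions. On regular trees, H\"aggstr\"om~\cite{Haggstrom} found an interval of non-uniqueness for each $q>2$. Uniqueness at large $p$ was proved by Jonasson~\cite{Jonasson} and by Grimmett and Janson~\cite{GJ}, and down to the conjectured threshold by Blanca, Gheissari, Park and Zhang~\cite{BGPZ}.

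When $q<1$, these monotonicity tools are lost. Beffara, Faipeur and Oke~\cite{BFO} prove uniqueness on lattices in certain subcritical and supercritical ranges of $p$. The work closest to ours is that of Park~\cite{Park}, who settled the supercritical case on the $\Delta$-regular tree with constant $p$. Together with the classical results in~\cite[Chapter~10]{Grimmett}, this shows that the regular tree has exactly one wired DLR measure for every $p$. Park's proof rests on the scalar message recursion of the tree and on its attracting fixed point, and neither is available on a graph with cycles.

There has also been recent progress on finite graphs. Bencs, Borb\'enyi and Csikv\'ari~\cite{BBC} found a polymer representation with negative activities for $q<1$. They used it to prove that the free energy converges along locally convergent sequences of bounded degree, and that adjacent edges are negatively correlated. For forests, the latter was also proved by Purbhoo~\cite{Purbhoo}.

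Our first result extends Park's uniqueness theorem to all graphs and all edge parameters.

\begin{theorem*}[Wired-DLR uniqueness on every graph, informal]
Let $0<q<1$, and let $G$ be an infinite, connected, locally finite graph with arbitrary parameters $p_e\in(0,1)$. There is at most one wired DLR measure on $G$. Any such measure equals the local limit $\mu^*$ of the all-wired finite-volume measures.
\end{theorem*}

The wired specification is not quasilocal, so a local limit need not obviously satisfy it. On the regular tree this step is classical~\cite[Chapter~10]{Grimmett}. Our second result carries it out for a large class of graphs.

\begin{theorem*}[Existence on unimodular graphs, informal]
Let $0<q<1$. On an infinite unimodular random graph, $\mu^*$ is almost surely a wired DLR measure. In particular, every infinite Cayley graph has exactly one wired DLR measure for each $p\in(0,1)$.
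\end{theorem*}

See Theorems~\ref{thm:unique} and~\ref{thm:exist}. We do not prove existence on an arbitrary graph; Remark~\ref{rem:open} states exactly what is missing. We also show that if a single sequence of boundary conditions has a limit without infinite clusters, then all sequences of boundary conditions have the same limit (Corollary~\ref{cor:phase}). The uniqueness theorem extends to the arboreal gas (Corollary~\ref{cor:arboreal}), whose wired limit on regular trees was studied in~\cite{Easo,RX}.

Uniqueness follows from a two-sided comparison in a finite volume $\Lambda$. Let $\xi$ be any boundary condition, with wired class $\Cw(\xi)$, and let $\one$ be the all-wired one. We prove that
\begin{equation}\label{eq:intro}
 \mu^\xi_\Lambda\bigl(v\sim\Cw(\xi)\bigr)
 \le\mu^{\one}_\Lambda(v\lr\partial\Lambda)
 \le\mu^\xi_\Lambda(v\lr\partial\Lambda).
\end{equation}
The gap in the first inequality controls the distance between the local marginals of $\mu^\xi_\Lambda$ and $\mu^{\one}_\Lambda$. If $\xi$ is induced by a wired DLR measure $\nu$, the outer terms average to $\nu(v\lr\infty)$ and $\nu(v\lr\partial\Lambda)$. Their difference vanishes as $\Lambda$ grows, whatever the geometry of $G$.

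The first inequality in~\eqref{eq:intro}, the control of marginals, and the convergence of the all-wired measures all come from the positivity discovered in~\cite{BBC}, which we reprove in the form we need. The new ingredient is the second inequality. To obtain it, we extend the polymer recursion so that it carries an observable of the boundary clusters, and deduce that these clusters shrink stochastically when other vertices are made absorbing (Lemma~\ref{lem:absorb}). Our derivation of the recursion uses the classical equivalence between undirected and directed reachability~\cite{McDiarmid}, and is inspired by the cluster-popping algorithm for $q=0$~\cite{GP,GuoJerrum}.

For existence, we take the limit of the configuration together with its connectivity relation, in the spirit of the augmented Gibbs measures of Halberstam and Hutchcroft~\cite{HH}. The only possible obstruction is an infinite cluster that is not attached to the boundary. A trifurcation count in the manner of Burton and Keane~\cite{BK}, made in a small external field, shows that there are at most two such clusters. They can then be removed by a bounded reweighting.

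Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:recursion} proves the recursion and its two monotonicity consequences, and Section~\ref{sec:wsm} derives the finite-volume comparison. Sections~\ref{sec:unique} and~\ref{sec:exist} prove uniqueness and existence.

\section{Preliminaries}\label{sec:prelim}

Throughout, $0<q<1$ and
\[
 r:=1-q,\qquad \lambda:=\frac{1-q}{q}.
\]
Graphs may have parallel edges but have no loops. For a vertex set $A$, let $E(A)$ be the set of edges with both endpoints in $A$. We abbreviate $W\cup\{v\}$ to $W\cup v$.

\subsection{The finite-volume random-cluster model}

Let $H=(V,E)$ be finite. In finite graphs we allow $p_e\in[0,1]$. Write $\PP$ and $\EE$ for Bernoulli percolation with these parameters. For $W\subseteq V$, let $k_W(\omega)$ be the number of open clusters disjoint from $W$, and put
\[
 Z(W):=\EE\bigl[q^{k_W}\bigr],\qquad
 \phi^W(\omega):=\frac{\PP(\omega)\,q^{k_W(\omega)}}{Z(W)}.
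\]
Thus $\phi^W$ is the random-cluster measure with the set $W$ wired, and $\phi^\varnothing$ is the free measure. Since $k_W-k_{W\cup v}=\one_{\{v\nlr W\}}$, we have
\begin{equation}\label{eq:one-vertex}
 q^{k_{W\cup v}}=q^{k_W}\bigl(1+\lambda\one_{\{v\nlr W\}}\bigr).
\end{equation}
In particular $\phi^W\le q^{-1}\phi^{W\cup v}$. Define
\begin{equation}\label{eq:ell}
 \ell_A(W):=\log\frac{Z(W\cup A)}{Z(W)},
 \qquad\text{so that}\qquad
 \ell_v(W)=\log\bigl(1+\lambda\phi^W(v\nlr W)\bigr).
\end{equation}
Telescoping gives $0\le\ell_A\le|A|\log(1/q)$. Given all other edges, an edge $e$ is open with probability either $p_e$ or
\[
 \widehat p_e:=\frac{p_e}{p_e+q(1-p_e)}\in[p_e,\,p_e/q].
\]

\subsection{Boundary conditions}\label{subsec:bc}

Let $G=(V,E)$ be infinite, connected and locally finite, with $p_e\in(0,1)$. For finite $\Lambda\subset V$, let $E_\Lambda$ be the set of edges with an endpoint in $\Lambda$, and let $\partial\Lambda$ be the set of vertices outside $\Lambda$ with a neighbor in $\Lambda$. Put $G_\Lambda:=(\Lambda\cup\partial\Lambda,E_\Lambda)$.

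A \emph{boundary condition} $\xi$ is a partition of $\partial\Lambda$ together with a set $\Cw(\xi)$, which is either empty or one of the parts. Any number of parts may be non-singletons. Form $G^\xi_\Lambda$ from $G_\Lambda$ by joining every two vertices in the same part by an edge of parameter $1$. Let $\mu_\Lambda^\xi$ be the law on $E_\Lambda$ of the random-cluster measure of $G^\xi_\Lambda$. We write $v\sim\Cw(\xi)$ if $v$ is connected to $\Cw(\xi)$ in $G_\Lambda^\xi$. The added edges do not affect the event $\{v\lr\partial\Lambda\}$. The all-wired condition $\one$ has $\Cw(\one)=\partial\Lambda$, and we set
\[
 \theta_\Lambda(v):=\mu^{\one}_\Lambda(v\lr\partial\Lambda).
\]
Both $\mu^\xi_\Lambda$ and $\mu^{\one}_\Lambda$ can be realized on the same graph $G_\Lambda^\xi$. As laws on $E_\Lambda$,
\begin{equation}\label{eq:realize}
 \mu_\Lambda^\xi=\phi^{\Cw(\xi)},\qquad \mu_\Lambda^{\one}=\phi^{\partial\Lambda}.
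\end{equation}

\subsection{The wired DLR specification}

\begin{definition}[Wired DLR measure]\label{def:dlr}
A probability measure $\nu$ on $\{0,1\}^E$ is a \emph{wired DLR measure} if the following holds for every finite $D\subset E$. Given the edges outside $D$, the probability that $\omega|_D=\zeta$ is almost surely proportional to $\PP(\zeta)q^{k}$, where $k$ is the number of \emph{finite} clusters of the combined configuration that contain an endpoint of an edge of $D$.
\end{definition}

Counting the finite clusters that meet a larger finite vertex set changes $k$ by an amount independent of $\zeta$. Hence the condition for $D$ implies the condition for all subsets of $D$, and it suffices to check it along an exhaustion. On the regular tree this is the definition used in~\cite{Park}.

For $D=E_\Lambda$, the conditional law is $\mu_\Lambda^{\xi_\Lambda(\omega)}$. Here two vertices of $\partial\Lambda$ are in the same part of $\xi_\Lambda(\omega)$ if their clusters in $\omega\setminus E_\Lambda$ coincide or are both infinite, and $\Cw(\xi_\Lambda(\omega))$ consists of those whose cluster is infinite. For $v\in\Lambda$,
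\begin{equation}\label{eq:infinity}
 v\sim\Cw\bigl(\xi_\Lambda(\omega)\bigr)\quad\Longleftrightarrow\quad v\lr\infty\text{ in }\omega .
\end{equation}
Indeed, removing the finitely many edges of $E_\Lambda$ from an infinite cluster leaves an infinite piece.

\subsection{Unimodular random graphs}

A random rooted, connected, locally finite graph $(G,o)$, with its edges marked by the parameters $p_e$, is \emph{unimodular}~\cite{AL} if it satisfies the mass-transport principle
\[
 \mathsf E\sum_{x\in V}f(G,o,x)=\mathsf E\sum_{x\in V}f(G,x,o)
\]
for every nonnegative measurable function $f$ of doubly rooted marked graphs up to isomorphism. Examples with constant $p$ are Cayley graphs, unimodular quasi-transitive graphs with a suitable random root, and local weak limits of finite graphs. This notion is used only in Section~\ref{subsec:trif}.

\section{A recursion in the wired set}\label{sec:recursion}

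In this section $H=(V,E)$ is finite. For $U\subseteq V$, let $Z_U(\cdot)$ be the partition function of the induced graph $H[U]$, and put $z(U):=Z_U(\varnothing)$, with $z(\varnothing)=1$. For disjoint $X,Y\subseteq V$, let $\chi(X,Y)$ be the product of $1-p_e$ over the edges between $X$ and $Y$.

\subsection{Directed percolation}

Replace each edge $e$ by two opposite arcs, and let all arcs be open independently, those of $e$ with probability $p_e$. We say that $x$ \emph{reaches} a set if an open directed path, possibly of length zero, leads from $x$ to that set.

We use the following classical observation~\cite{McDiarmid}. The set $J$ of vertices that reach a given set $B$ has the same law as the union of the undirected percolation clusters that meet $B$. To see this, grow a set from $B$ by repeatedly choosing an untested edge between the current set and its complement, testing the arc that points into the set, and adding its tail if it is open. Each edge is tested at most once, so this search has the same law as the undirected one. Moreover, the event $\{J=I\}$ depends only on arcs with head in $I$.

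An \emph{exploration rule} lists the vertices as $x_1,x_2,\ldots$, where $x_1$ is fixed and $x_{i+1}$ is determined by the states of the arcs leaving $x_1,\ldots,x_i$. Call $x_i$ a \emph{leader} if it does not reach $\{x_1,\ldots,x_{i-1}\}$.

\begin{lemma}\label{lem:leaders}
For every exploration rule, the number $L$ of leaders satisfies $\EE[q^L]=z(V)$.
\end{lemma}

\begin{proof}
Put $J_0:=\varnothing$. While $J_j\ne V$, let $y_{j+1}$ be the first listed vertex outside $J_j$, and let $J_{j+1}$ be the set of vertices that reach $\{y_1,\ldots,y_{j+1}\}$. No open arc enters $J_j$ from outside, and $J_j$ contains all vertices listed before $y_{j+1}$. So $y_{j+1}$ is a leader. Every other vertex of $J_{j+1}\setminus J_j$ reaches $y_{j+1}$ and is listed after it. Hence the leaders are exactly $y_1,\ldots,y_L$.

Let $\mathcal G_j$ record $J_1,\ldots,J_j$ and the states of all arcs with an endpoint in $J_j$. We claim that, given $\mathcal G_j$, the arcs inside $U:=V\setminus J_j$ have their original product law. Assume this for $j$. The vertex $y_{j+1}$ is $\mathcal G_j$-measurable, since the rule selects it from arcs that leave vertices of $J_j$. The event $\{J_{j+1}\setminus J_j=I\}$ then depends only on arcs of $H[U]$ with head in $I$. This proves the claim for $j+1$.

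It follows that, given $\mathcal G_j$, the set $J_{j+1}\setminus J_j$ has the law of the percolation cluster $C$ of $y_{j+1}$ in $H[U]$. Conditioning on that cluster gives $z(U)=q\,\EE[z(U\setminus C)]$. Therefore $q^jz(V\setminus J_j)$, stopped at $j=L$, is a martingale. It starts at $z(V)$ and ends at $q^L$.
\end{proof}

\begin{lemma}\label{lem:polymer}
There are numbers $c_b(B)\ge0$, indexed by $b\in B\subseteq V$, such that for all $b\in U\subseteq V$,
\[
 z(U)=q\sum_{B:\ b\in B\subseteq U}c_b(B)\,\chi(B,U\setminus B)\,Z_U(B).
\]
\end{lemma}

\begin{proof}
Fix a total order on $V$, and use the following rule on $H[U]$. Start with $b$. As long as some open arc leads from a listed vertex to an unlisted one, list the smallest such unlisted vertex. When this first fails, the listed vertices form the set $O$ of vertices reached by $b$. List the remaining vertices in increasing order.

We have $O=B$ exactly when $b$ reaches every vertex of $B$ inside $H[B]$ and all arcs from $B$ to $U\setminus B$ are closed. The second condition has probability $\chi(B,U\setminus B)$. On $\{O=B\}$, the order in which $B$ is listed and the number $L_B$ of leaders in $B$ depend only on the arcs inside $B$. Set
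\[
 c_b(B):=\EE\bigl[q^{L_B-1};\ b\text{ reaches every vertex of $B$ inside }H[B]\bigr].
\]
This does not depend on $U$.

On $\{O=B\}$, a vertex of $U\setminus B$ is a leader exactly when it reaches neither $B$ nor a smaller vertex of $U\setminus B$. The number $L'$ of such vertices depends only on arcs with tail in $U\setminus B$. If $J$ is the set of vertices that reach $B$, then $L'$ is the number of leaders of $H[U\setminus J]$ in the fixed order. By Lemma~\ref{lem:leaders} and the observation preceding it,
\[
 \EE[q^{L'}]=\EE[z(U\setminus J)]=Z_U(B).
\]
The three families of arcs just used are disjoint, so
\[
 \EE[q^L;\,O=B]=q\,c_b(B)\,\chi(B,U\setminus B)\,Z_U(B).
\]
Sum over $B$ and apply Lemma~\ref{lem:leaders} to $H[U]$.
\end{proof}

\subsection{The recursion with an observable}

Put $w_b(B):=c_b(B)\chi(B,V\setminus B)\ge0$. Let $\omega^B$ be obtained from $\omega$ by closing every edge incident to $B$. We call $F:\{0,1\}^E\to\mathbb R$ a \emph{$W$-observable} if it depends only on the set of open edges in the clusters that meet $W$.

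\begin{proposition}[Wired-set recursion]\label{prop:recursion}
Let $W\subseteq V$ and $b\notin W$, and let $F$ be a $W$-observable. With sums over all $B$ such that $b\in B\subseteq V\setminus W$,
\begin{align}
 \EE\bigl[Fq^{k_W};\,b\nlr W\bigr]
 &=q\sum_Bw_b(B)\,\EE\bigl[F(\omega^B)\,q^{k_{W\cup B}(\omega)}\bigr],\label{eq:rec1}\\
 \EE\bigl[Fq^{k_W}\bigr]
 &=\EE\bigl[Fq^{k_{W\cup b}}\bigr]-r\sum_Bw_b(B)\,\EE\bigl[F(\omega^B)\,q^{k_{W\cup B}(\omega)}\bigr].\label{eq:rec2}
\end{align}
In particular,
\begin{equation}\label{eq:recZ}
 Z(W)=Z(W\cup b)-r\sum_Bw_b(B)\,Z(W\cup B).
\end{equation}
\end{proposition}

\begin{proof}
For $I\supseteq W$, write $U=V\setminus I$ and
\[
 \Psi(I):=\EE\bigl[F(\omega^U);\ \text{every vertex of $I$ is connected to $W$ inside }H[I]\bigr].
\]
Decomposing according to the set $I$ of vertices connected to $W$ gives
\begin{equation}\label{eq:left}
 \EE\bigl[Fq^{k_W};\,b\nlr W\bigr]=\sum_{I\not\ni b}\Psi(I)\,\chi(I,U)\,z(U).
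\end{equation}
Now fix $B$, and decompose according to the set $I$ of vertices connected to $W$ in $\omega^B$. This forces the edges between $I$ and $U\setminus B$ to be closed, and puts no condition on those between $I$ and $B$. The clusters of $\omega$ disjoint from $W\cup B$ are then exactly the clusters in $H[U]$ disjoint from $B$. Thus
\begin{equation}\label{eq:right}
 \EE\bigl[F(\omega^B)\,q^{k_{W\cup B}}\bigr]=\sum_{I:\ I\cap B=\varnothing}\Psi(I)\,\chi(I,U\setminus B)\,Z_U(B).
\end{equation}
For $B\subseteq U$ we have $w_b(B)\chi(I,U\setminus B)=c_b(B)\chi(B,U\setminus B)\chi(I,U)$. Inserting Lemma~\ref{lem:polymer} into~\eqref{eq:left} and comparing with~\eqref{eq:right} therefore gives~\eqref{eq:rec1}. Identity~\eqref{eq:rec2} follows from~\eqref{eq:one-vertex}, since $\lambda q=r$. Taking $F\equiv1$ gives~\eqref{eq:recZ}.
\end{proof}

\subsection{Two monotonicity properties}

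Equation~\eqref{eq:recZ} is the recursion of a polymer gas with negative activities, as in~\cite[Section~4]{BBC}. The next lemma is a form of the positivity in~\cite[Theorem~4.1]{BBC}; see~\cite{SS} for the general theory. We include the short proof.

\begin{lemma}\label{lem:positive}
For all $A\subseteq V$ and $W\subseteq S\subseteq V$,
\[
 0\le\ell_A(W)-\ell_A(S)\le\sum_{v\in A}\bigl(\ell_v(W)-\ell_v(S)\bigr).
\]
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the cone of nonnegative linear combinations of the functions $W\mapsto\one_{\{M\cap W=\varnothing\}}$, $M\subseteq V$. It contains the nonnegative constants and is closed under products. Being finitely generated, it is closed under pointwise limits.

We show, by downward induction on $X\subseteq V$, that $W\mapsto\ell_v(W\cup X)$ lies in $\mathcal K$ for every $v$. If $v\in X$, this function is zero. Otherwise~\eqref{eq:recZ} gives
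\[
 1-e^{-\ell_v(W\cup X)}
 =r\sum_{B:\ v\in B\subseteq V\setminus X}w_v(B)\,\one_{\{B\cap W=\varnothing\}}\,e^{\ell_B(W\cup X\cup v)}=:f(W),
\]
where both sides vanish if $v\in W$. The exponent on the right telescopes into terms $\ell_u(W\cup X')$ with $X'\supseteq X\cup v$. So $f\in\mathcal K$ by induction. Since $0\le f<1$, also $\ell_v(\cdot\cup X)=\sum_{n\ge1}f^n/n\in\mathcal K$.

Taking $X=\varnothing$, write $\ell_v(W)=\sum_Mm_v(M)\one_{\{M\cap W=\varnothing\}}$ with $m_v\ge0$. For every $X$, the difference $\ell_v(W\cup X)-\ell_v(S\cup X)$ is the total $m_v$-weight of the sets that meet $S$ and avoid $W\cup X$. It therefore lies between $0$ and $\ell_v(W)-\ell_v(S)$. Telescoping $\ell_A$ over the vertices of $A$ finishes the proof.
\end{proof}

The second property is the key to the paper. We make a set $T$ \emph{absorbing}: its vertices are wired, but paths may not pass through them.

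\begin{lemma}[Monotonicity under absorption]\label{lem:absorb}
Let $S\subseteq V$, and let $F$ be an increasing $S$-observable. Then
\[
 \alpha(T):=\phi^{S\cup T}\bigl[F(\omega^T)\bigr]
\]
is a nonincreasing function of $T\subseteq V\setminus S$.
\end{lemma}

\begin{proof}
We prove by downward induction on $T$ that $\alpha(T')\le\alpha(T)$ for all $T'\supseteq T$. Put $W:=S\cup T$. It suffices to show that $\alpha(T\cup b)\le\alpha(T)$ for each $b\notin W$.

The function $\omega\mapsto F(\omega^T)$ is a $W$-observable, so~\eqref{eq:rec2} applies to it. Since $F$ is increasing, $F(\omega^T)\ge F(\omega^{T\cup b})$. Hence
\[
 Z(W)\,\alpha(T)\ge Z(W\cup b)\,\alpha(T\cup b)-r\sum_Bw_b(B)\,Z(W\cup B)\,\alpha(T\cup B).
\]
Every $B$ in the sum contains $b$, so the induction hypothesis at $T\cup b$ gives $\alpha(T\cup B)\le\alpha(T\cup b)$. As $r>0$, we obtain
\[
 Z(W)\,\alpha(T)\ge\alpha(T\cup b)\Bigl(Z(W\cup b)-r\sum_Bw_b(B)\,Z(W\cup B)\Bigr)=\alpha(T\cup b)\,Z(W)
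\]
by~\eqref{eq:recZ}.
\end{proof}

\section{Weak spatial mixing under arbitrary boundary conditions}\label{sec:wsm}

We now compare the measures obtained by wiring two nested sets in a finite graph $H$.

\begin{theorem}[Two-sided comparison]\label{thm:sandwich}
For all $W\subseteq S\subseteq V$ and $v\in V$,
\[
 \phi^W(v\lr W)\le\phi^S(v\lr S)\le\phi^W(v\lr S).
\]
\end{theorem}

\begin{proof}
The first inequality is $\ell_v(W)\ge\ell_v(S)$, by~\eqref{eq:ell} and Lemma~\ref{lem:positive}. For the second we may assume $v\notin S$. Put $F:=q^{k_W-k_S}$. The exponent counts the clusters that meet $S$ but not $W$, and opening an edge cannot increase this number. Since $q<1$, $F$ is an increasing $S$-observable. With $\alpha$ as in Lemma~\ref{lem:absorb}, we have $\phi^W=F\phi^S/\alpha(\varnothing)$. Apply~\eqref{eq:rec1} with wired set $S$, first to $F$ and then to the constant $1$:
\[
 \phi^W(v\nlr S)
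 =q\sum_Bw_v(B)\frac{Z(S\cup B)}{Z(S)}\,\frac{\alpha(B)}{\alpha(\varnothing)}
 \le q\sum_Bw_v(B)\frac{Z(S\cup B)}{Z(S)}
 =\phi^S(v\nlr S).\qedhere
\]
\end{proof}

Connection probabilities of single vertices control all local marginals.

\begin{proposition}\label{prop:tv}
For all $A\subseteq V$ and $W\subseteq S\subseteq V$,
\[
 \bigl\|\phi^W|_{E(A)}-\phi^S|_{E(A)}\bigr\|_{\TV}
 \le\sum_{v\in A}\bigl(\ell_v(W)-\ell_v(S)\bigr)
 \le\lambda\sum_{v\in A}\bigl(\phi^S(v\lr S)-\phi^W(v\lr W)\bigr).
\]
\end{proposition}

\begin{proof}
Fix $\zeta\in\{0,1\}^{E(A)}$. Define $Z^\zeta$ and $\ell^\zeta$ by replacing $p_e$ with $\zeta(e)$ on $E(A)$. For any $X\subseteq V$, the count $k_{X\cup A}$ does not depend on the edges of $E(A)$, so $Z^\zeta(X\cup A)=Z(X\cup A)$. Therefore
\[
 \phi^X\bigl(\omega|_{E(A)}=\zeta\bigr)=\PP(\zeta)\frac{Z^\zeta(X)}{Z(X)}=\PP(\zeta)\exp\bigl(\ell_A(X)-\ell^\zeta_A(X)\bigr).
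\]
Lemma~\ref{lem:positive}, for the modified parameters, gives $\ell_A^\zeta(S)\le\ell_A^\zeta(W)$. Hence $\phi^S|_{E(A)}\ge e^{-\delta}\phi^W|_{E(A)}$, where $\delta:=\ell_A(W)-\ell_A(S)$. The total variation distance is thus at most $1-e^{-\delta}\le\delta$. The two stated bounds now follow from Lemma~\ref{lem:positive} and~\eqref{eq:ell}.
\end{proof}

By~\eqref{eq:realize}, these results apply to every boundary condition.

\begin{corollary}[Weak spatial mixing]\label{cor:wsm}
Let $G$ be as in Section~\ref{subsec:bc}, let $A\subseteq\Lambda$ be finite, and let $\xi$ be a boundary condition on $\partial\Lambda$. Then~\eqref{eq:intro} holds for every $v\in\Lambda$, and
\begin{align*}
 \bigl\|\mu^\xi_\Lambda|_{E(A)}-\mu^{\one}_\Lambda|_{E(A)}\bigr\|_{\TV}
 &\le\lambda\sum_{v\in A}\Bigl(\theta_\Lambda(v)-\mu^\xi_\Lambda\bigl(v\sim\Cw(\xi)\bigr)\Bigr)\\
 &\le\lambda\sum_{v\in A}\mu^\xi_\Lambda\bigl(v\lr\partial\Lambda,\ v\not\sim\Cw(\xi)\bigr).
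\end{align*}
\end{corollary}

\section{Uniqueness of the infinite-volume wired measure}\label{sec:unique}

From now on, $G=(V,E)$ is infinite, connected and locally finite, with $p_e\in(0,1)$.

\begin{lemma}[The all-wired limit]\label{lem:limit}
As $\Lambda\uparrow V$, the numbers $\theta_\Lambda(v)$ decrease to a limit $\theta^*(v)$, and $\mu^{\one}_\Lambda$ converges locally to a probability measure $\mu^*$. Neither limit depends on the exhaustion.
\end{lemma}

\begin{proof}
Let $A\subseteq\Lambda\subseteq\Lambda'$. On $G_{\Lambda'}$, take $W=\partial\Lambda'$ and let $S$ consist of all vertices outside $\Lambda$. Then $\phi^W=\mu^{\one}_{\Lambda'}$, and the marginal of $\phi^S$ on $E_\Lambda$ is $\mu^{\one}_\Lambda$. Theorem~\ref{thm:sandwich} gives $\theta_{\Lambda'}(v)\le\theta_\Lambda(v)$. Proposition~\ref{prop:tv} bounds the distance between the two marginals on $E(A)$ by $\lambda\sum_{v\in A}(\theta_\Lambda(v)-\theta_{\Lambda'}(v))$. So these marginals form a Cauchy net.
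\end{proof}

\begin{theorem}[Wired-DLR uniqueness on every graph]\label{thm:unique}
Let $0<q<1$, and let $G$ be an infinite, connected, locally finite graph with parameters $p_e\in(0,1)$. If $\nu$ is a wired DLR measure on $G$, then $\nu=\mu^*$, and $\nu(v\lr\infty)=\theta^*(v)$ for every $v$.
\end{theorem}

\begin{proof}
Let $A\subseteq\Lambda$ be finite. Under $\nu$, the conditional law on $E_\Lambda$ given the other edges is $\mu_\Lambda^{\xi_\Lambda(\omega)}$. Average Corollary~\ref{cor:wsm} over $\xi_\Lambda(\omega)$. By convexity of total variation and~\eqref{eq:infinity},
\[
 \bigl\|\nu|_{E(A)}-\mu^{\one}_\Lambda|_{E(A)}\bigr\|_{\TV}
 \le\lambda\sum_{v\in A}\nu\bigl(v\lr\partial\Lambda,\ v\nlr\infty\bigr).
\]
As $\Lambda\uparrow V$, each event on the right decreases to the empty set. By Lemma~\ref{lem:limit}, $\nu$ and $\mu^*$ agree on $E(A)$. Since $A$ is arbitrary, $\nu=\mu^*$.

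Averaging~\eqref{eq:intro} in the same way gives $\nu(v\lr\infty)\le\theta_\Lambda(v)\le\nu(v\lr\partial\Lambda)$. Letting $\Lambda\uparrow V$ proves the last assertion.
\end{proof}

The comparison also constrains the limits under other boundary conditions, such as the free one.

\begin{corollary}[Other boundary conditions]\label{cor:phase}
Let $\nu$ be a local limit of measures $\mu^{\xi_n}_{\Lambda_n}$ with $\Lambda_n\uparrow V$.
\begin{enumerate}[(i)]
\item For every $v$, we have $\nu(v\lr\infty)\ge\theta^*(v)$.
\item If $\nu$ almost surely has no infinite cluster, then $\mu^\xi_\Lambda\to\mu^*$ locally as $\Lambda\uparrow V$, uniformly in $\xi$.
\end{enumerate}
\end{corollary}

\begin{proof}
For $v\in\Lambda\subseteq\Lambda_n$, inequality~\eqref{eq:intro} gives
\[
 \mu^{\xi_n}_{\Lambda_n}(v\lr\partial\Lambda)\ge\mu^{\xi_n}_{\Lambda_n}(v\lr\partial\Lambda_n)\ge\theta^*(v).
\]
Letting $n\to\infty$ and then $\Lambda\uparrow V$ proves (i). In case (ii) it follows that $\theta^*\equiv0$. The first bound of Corollary~\ref{cor:wsm} is at most $\lambda\sum_{v\in A}\theta_\Lambda(v)$, which then tends to zero.
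\end{proof}

The \emph{arboreal gas} with weights $\beta_e\in(0,\infty)$ and boundary condition $\xi$ gives weight $\prod_{e\text{ open}}\beta_e$ to each configuration on $E_\Lambda$ that is acyclic after the parts of $\xi$ are contracted. It is the limit of $\mu^\xi_\Lambda$ as $q\to0$ with $p_e/(1-p_e)=q\beta_e$. Its wired DLR measures are those whose conditional law on each $E_\Lambda$ is the arboreal gas with boundary condition $\xi_\Lambda(\omega)$.

\begin{corollary}[Arboreal gas]\label{cor:arboreal}
On every infinite, connected, locally finite graph, the arboreal gas has at most one wired DLR measure.
\end{corollary}

\begin{proof}
For $v\notin S$, put $x:=\phi^S(v\nlr S)$ and $x':=\phi^W(v\nlr W)\ge x$. By~\eqref{eq:ell}, $\ell_v(W)-\ell_v(S)\le(x'-x)/x$. Closing all edges at $v$ shows that $x\ge\prod_{e\ni v}(1-\widehat p_e)=\prod_{e\ni v}(1+\beta_e)^{-1}$. So in Corollary~\ref{cor:wsm} the factor $\lambda$ in the term of $v$ may be replaced by $\prod_{e\ni v}(1+\beta_e)$. This bound survives the limit $q\to0$. As in the proof of Theorem~\ref{thm:unique}, the all-wired measures then converge locally to any given wired DLR measure, so there is at most one.
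\end{proof}

\section{Existence on unimodular graphs}\label{sec:exist}

It remains to ask whether $\mu^*$ is a wired DLR measure. The first two subsections apply to every $G$.

\subsection{The limit with its connectivity relation}

For finite $\Lambda$ and $\eps\in[0,1)$, form $G_{\Lambda,\eps}$ from $G_\Lambda$ by identifying $\partial\Lambda$ to one vertex $g$ and joining each vertex of $\Lambda$ to $g$ by an \emph{extra edge} of parameter $\eps$. Let $\mu_{\Lambda,\eps}:=\phi^{\{g\}}$ on this graph. Thus $\mu_{\Lambda,0}=\mu^{\one}_\Lambda$.

Two operations amount to enlarging the wired set.
\begin{enumerate}
\item[(W1)] For $K\subseteq\Lambda$, wiring $\Lambda\setminus K$ to $g$ turns the model on $G_{\Lambda,\eps}$ into the model on $G_{K,\eps}$.
\item[(W2)] Attach to each vertex of $\Lambda$ in $G_{\Lambda,0}$ a new leaf, by an edge of parameter $\eps$. While the leaves are unwired, their edges are independent of the rest and multiply all partition functions by the same constant. Wiring the leaves to $g$ produces $G_{\Lambda,\eps}$.
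\end{enumerate}

For $A\subseteq\Lambda$, let $\pi_A$ be the partition of $A\cup g$ induced by the open edges outside $E(A)$, extra edges included. We write $|\pi|$ for the number of blocks of $\pi$ and $\vee$ for the join of partitions. In a join, a configuration on $E(A)$ stands for the partition of $A\cup g$ into its clusters.

\begin{lemma}\label{lem:augmented}
For each finite $A$, the law of $(\omega|_{E(A)},\pi_A)$ under $\mu_{\Lambda,\eps}$ converges as $\Lambda\uparrow V$ with $\eps$ fixed. It also converges as $\Lambda\uparrow V$ and $\eps\to0$ jointly. The limits do not depend on the sequences chosen.
\end{lemma}

\begin{proof}
Put $y(\pi):=\phi^{A\cup g}(\pi_A=\pi)$ on $G_{\Lambda,\eps}$. Under $\mu_{\Lambda,\eps}$, the pair $(\zeta,\pi)$ has probability proportional to $\PP(\zeta)y(\pi)q^{|\pi\vee\zeta|}$. So it suffices to show that $y$ converges.

For a partition $\sigma$ of $A\cup g$, delete $E(A)$ and join the vertices in each block of $\sigma$ by edges of parameter $1$. Let $\mathcal L_\sigma(\Lambda,\eps)$ be the value of $\ell_A(\{g\})$ in this modified graph. Then
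\begin{equation}\label{eq:linear}
 \sum_\pi y(\pi)\,q^{|\pi\vee\sigma|-1}=\exp\bigl(-\mathcal L_\sigma(\Lambda,\eps)\bigr).
\end{equation}
Lemma~\ref{lem:positive}, with (W1) and (W2), gives
\[
 \mathcal L_\sigma(K,\eps)\le\mathcal L_\sigma(\Lambda,\eps)\le\mathcal L_\sigma(\Lambda,0)\le|A|\log(1/q)
 \qquad(A\subseteq K\subseteq\Lambda).
\]
So $\mathcal L_\sigma$ converges for fixed $\eps$. Since $\mathcal L_\sigma(K,\cdot)$ is continuous, it also converges in the joint limit, to $\sup_K\mathcal L_\sigma(K,0)$.

It remains to invert~\eqref{eq:linear}. Counting colorings for integer $q$ gives the polynomial identity
\[
 q^{|\pi\vee\sigma|}=\sum_{\tau\text{ coarser than }\pi\text{ and }\sigma}q(q-1)\cdots(q-|\tau|+1).
\]
It factors the matrix $(q^{|\pi\vee\sigma|})_{\pi,\sigma}$ as $MDM^{\mathsf T}$, with $M$ unitriangular and $D$ diagonal. The diagonal entries of $D$ are nonzero because $0<q<1$.
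\end{proof}

The pair $(\omega|_{E(A)},\pi_A)$ determines the corresponding pair for each subset of $A$. Hence the joint limit defines a law $\mathbf P$ of $(\omega,(\pi_A)_A)$, whose $\omega$-marginal is $\mu^*$. The next lemma says that connections through infinity occur only in the block of $g$.

\begin{lemma}\label{lem:structure}
The following hold $\mathbf P$-almost surely, for all finite $A$ and $x,y\in A$.
\begin{enumerate}[(i)]
\item If $x\lr y$ in $\omega\setminus E(A)$, then $x$ and $y$ are in the same block of $\pi_A$.
\item If $x$ is in the block of $g$, then its cluster in $\omega\setminus E(A)$ is infinite.
\item If $x$ and $y$ are in a common block that does not contain $g$, then $x\lr y$ in $\omega\setminus E(A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A violation of (i) by a specified finite path is a cylinder event of probability zero in finite volume. A violation of (ii) by a specified finite cluster $C$ is also a cylinder event. For large $\Lambda$ it requires an open extra edge at $C$, so its probability is at most $|C|\eps/q\to0$. This proves (i) and (ii).

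For (iii), let $F_K$ be the event that $x$ and $y$ are joined by an open path in $E(K)\setminus E(A)$. Its indicator is an increasing $\{x\}$-observable. Let $\psi_{\Lambda,\eps}$ be the measure $\phi^{\{x,g\}}$ on $G_{\Lambda,\eps}$, and put $a(\Lambda,\eps):=\psi_{\Lambda,\eps}(F_\Lambda)$. Lemma~\ref{lem:absorb} with $S=\{x\}$, applied to (W1) and (W2), gives
\[
 a(K,\eps)\le\psi_{\Lambda,\eps}(F_K)\le a(\Lambda,\eps)\le a(\Lambda,0)
 \qquad(A\subseteq K\subseteq\Lambda).
\]
In particular $a(K,0)$ increases to a limit $a^*$. In finite volume, the hypothesis of (iii) implies $F_\Lambda$. The cylinder event that this hypothesis holds while $F_K$ fails thus has $\mu_{\Lambda,\eps}$-probability at most
\[
 q^{-1}\psi_{\Lambda,\eps}(F_\Lambda\setminus F_K)\le q^{-1}\bigl(a^*-a(K,\eps)\bigr).
\]
Its $\mathbf P$-probability is therefore at most $q^{-1}(a^*-a(K,0))$, which tends to zero as $K\uparrow V$.
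\end{proof}

\subsection{Stray clusters}

Write $x\sim g$ if $x$ and $g$ are in the same block of $\pi_{\{x\}}$. Equivalently, they are in the same block of $\pi_A\vee\omega|_{E(A)}$ for any finite $A\ni x$. By Lemma~\ref{lem:structure}, this property is constant on clusters and fails on finite clusters. Call an infinite cluster \emph{stray} if its vertices satisfy $x\not\sim g$, and let $N$ be the number of stray clusters.

Let $\mathcal H_A$ be generated by the edges outside $E(A)$ and the partitions $\pi_{A'}$ with $A'\supseteq A$. In finite volume, these variables do not depend on the edges of $E(A)$. The finite-volume conditional law on $E(A)$ depends only on $\pi_A$, so it passes to the limit:
\begin{equation}\label{eq:gibbs}
 \mathbf P\bigl(\omega|_{E(A)}=\zeta\,\big|\,\mathcal H_A\bigr)\propto\PP(\zeta)\,q^{|\pi_A\vee\zeta|}.
\end{equation}
In particular, every $\zeta$ has positive conditional probability.

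\begin{lemma}\label{lem:tilt}
If $N$ is $\mathbf P$-almost surely bounded by a constant, then $\mu^*$ is a wired DLR measure.
\end{lemma}

\begin{proof}
Let $\mathbf Q$ be the probability measure proportional to $q^{-N}\mathbf P$, and fix a finite $A$. By Lemma~\ref{lem:structure}, the blocks of $\pi_A\vee\omega|_{E(A)}$ other than that of $g$ correspond to the finite clusters and the stray clusters that meet $A$. Hence
\[
 \bigl|\pi_A\vee\omega|_{E(A)}\bigr|-N=1+\#\{\text{finite clusters meeting }A\}-N',
\]
where $N'$ counts the stray clusters disjoint from $A$.

The variable $N'$ is $\mathcal H_A$-measurable up to null sets. Indeed, the clusters disjoint from $A$ are determined by the edges outside $E(A)$. If $x$ lies in such a cluster, then by Lemma~\ref{lem:structure}(iii) its block in $\pi_{A\cup x}$ either contains $g$ or equals $\{x\}$, and $x\sim g$ exactly in the first case.

By~\eqref{eq:gibbs}, the $\mathbf Q$-conditional law on $E(A)$ given $\mathcal H_A$ is therefore the one in Definition~\ref{def:dlr}. It depends only on the edges outside $E(A)$, so the $\omega$-marginal of $\mathbf Q$ is a wired DLR measure. By Theorem~\ref{thm:unique}, this marginal is $\mu^*$.
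\end{proof}

\subsection{Counting trifurcations}\label{subsec:trif}

For a connected graph $C$ and $n\ge1$, let $T_n(C)$ be the set of vertices whose removal leaves at least three components with at least $n$ vertices each.

\begin{lemma}\label{lem:count}
If $C$ is finite, with $|C|$ vertices, then $|T_n(C)|\le|C|/n$.
\end{lemma}

\begin{proof}
Take a depth-first spanning tree of $C$, so that every edge of $C$ joins a vertex to one of its ancestors. Each component of $C-x$ not containing the root is then the subtree of a child of $x$. Call a vertex \emph{large} if its subtree has at least $n$ vertices. Every $x\in T_n(C)$ has at least two large children. The large vertices form a rooted tree, whose leaves have disjoint subtrees and so number at most $|C|/n$. A rooted tree has fewer vertices with two or more children than it has leaves.
\end{proof}

\begin{theorem}[Existence and uniqueness on unimodular graphs]\label{thm:exist}
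Let $0<q<1$, and let $(G,o)$ be an almost surely infinite unimodular random graph with edge parameters $p_e\in(0,1)$. Almost surely, $G$ has exactly one wired DLR measure, namely $\mu^*$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:unique} and Lemma~\ref{lem:tilt}, it suffices to show that $\mathbf P(N\le2)=1$ for almost every $G$.

Let $\mathcal T_n(v)$ be the event that $v\not\sim g$ and $v\in T_n(C_v)$, where $C_v$ is the cluster of $v$. Let $A$ be the ball of radius $n$ around $v$. In finite volume, $\mathcal T_n(v)$ is determined by $(\omega|_{E(A)},\pi_A)$: this pair shows whether $v\sim g$, which neighbors of $v$ are connected off $v$, and which of their components have at least $n$ vertices. By Lemma~\ref{lem:structure}, the same rule describes $\mathcal T_n(v)$ under $\mathbf P$. Lemma~\ref{lem:augmented} therefore gives
\begin{equation}\label{eq:tn}
 \mathbf P(\mathcal T_n(v))=\lim_{\eps\downarrow0}t_n(v,\eps),
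 \qquad\text{where}\quad
 t_n(v,\eps):=\lim_{\Lambda\uparrow V}\mu_{\Lambda,\eps}(\mathcal T_n(v)).
\end{equation}

Fix $\eps>0$. For a finite connected subgraph $C$ of $G$, let $\rho(C)$ be the limit as $\Lambda\uparrow V$ of the $\mu_{\Lambda,\eps}$-probability that $C$ is an open cluster of $G_{\Lambda,\eps}$. By Lemma~\ref{lem:augmented}, this limit exists and does not depend on the exhaustion. It is thus a measurable function of $(G,C)$ that is invariant under isomorphisms.

Condition on the edges of $E_\Lambda$. A cluster that has $j$ vertices and does not contain $g$ then has all its extra edges closed with probability
\[
 \frac{q(1-\eps)^j}{1-r(1-\eps)^j}\le(1-\eps)^j.
\]
Hence $\mu_{\Lambda,\eps}(v\not\sim g,\ |C_v|\ge j)\le(1-\eps)^j$, uniformly in $\Lambda$. Consequently $t_n(v,\eps)$ is the sum of $\rho(C)$ over the finite $C$ with $v\in T_n(C)$. Apply the mass-transport principle to
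\[
 f(G,x,y):=\sum_C\frac{\rho(C)}{|C|}\,\one_{\{x\in T_n(C),\ y\in C\}}.
\]
The mass sent by $o$ is $t_n(o,\eps)$. By Lemma~\ref{lem:count}, the mass it receives is at most $\frac1n\sum_{C\ni o}\rho(C)\le\frac1n$. So $\mathsf E\,t_n(o,\eps)\le1/n$. Fatou's lemma and~\eqref{eq:tn} give $\mathsf E\,\mathbf P(\mathcal T_n(o))\le1/n$. Thus, almost surely,
\begin{equation}\label{eq:notrif}
 \mathbf P\Bigl(\bigcap_{n\ge1}\mathcal T_n(v)\Bigr)=0
\end{equation}
for $v=o$. It then holds almost surely for all $v$, by the transport in which each vertex violating it sends unit mass to every vertex.

Fix such a $G$, and suppose that $\mathbf P(N\ge3)>0$. Some finite connected set $K$ then meets three stray clusters with positive probability. Put $A:=K\cup\partial K$. Each of the three clusters contains an infinite cluster of $\omega\setminus E(A)$ that meets $\partial K$. So there are vertices $y_1,y_2,y_3\in\partial K$ such that, with positive probability, they lie in distinct infinite clusters of $\omega\setminus E(A)$ and none is in the block of $g$ in $\pi_A$. This event belongs to $\mathcal H_A$.

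Attach $y_1,y_2,y_3$ as leaves to a spanning tree of $K$, and take the minimal subtree containing them. It has a vertex $x\in K$ of degree three. By~\eqref{eq:gibbs}, with positive probability the event above occurs and the open edges of $E(A)$ are exactly those of this subtree. The vertices of $K$ are isolated in $\omega\setminus E(A)$, so they are singletons of $\pi_A$ by Lemma~\ref{lem:structure}. Hence $x\not\sim g$, and removing $x$ splits its cluster into three infinite components. This contradicts~\eqref{eq:notrif}.
\end{proof}

\begin{remark}\label{rem:open}
On an arbitrary graph, a wired DLR measure exists if and only if
\[
 \mu^*(v\lr\infty)=\theta^*(v)\qquad\text{for every }v.
\]
Necessity is part of Theorem~\ref{thm:unique}. Conversely, $\mathbf P(v\sim g)=\theta^*(v)$, so the equalities give $N=0$ and Lemma~\ref{lem:tilt} applies. The inequality ``$\ge$'' always holds. Equality holds on unimodular graphs by Theorem~\ref{thm:exist}, and by Lemma~\ref{lem:tilt} on any graph where the number of infinite clusters is bounded under $\mu^*$. We do not know whether it can fail on other graphs. The uniqueness theorem does not depend on this question.
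\end{remark}

\end{document}
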